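\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bB}{\mathbf{B}}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Effective gaps and diffusion-limited mixing\\ at almost every diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast a passive scalar can decay under the advection--diffusion equation
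$$\partial_t\theta+u(t,x)\cdot\nabla\theta=\kappa\Delta\theta,\qquad \nabla\cdot u=0,$$
on a compact domain. Miles and Doering conjectured that no flow with $\|u(t)\|_{L^2}\le U$ produces more than exponential decay, at a rate of order $U^2/\kappa$. Rowan recently gave a counterexample, built for a single value of $\kappa$. We prove that the conjectured law holds for \emph{every} flow at \emph{most} diffusivities. For any such flow and any initial datum, in any dimension, the set of $\kappa$ with superexponential decay has zero logarithmic capacity. The decay rate exceeds $A(\kappa+U^2/\kappa)$ only on a fraction $O(e^{-cA})$ of any interval $[K,2K]$, uniformly in the flow, and the order $U^2/\kappa$ is optimal. For every bounded time-periodic flow in two dimensions, again outside a set of $\kappa$ of zero capacity, the Floquet solutions (``strange eigenmodes'') are complete and govern the long-time behavior of all solutions. No gap condition on the Laplacian is needed. The proofs start from estimates for large $\kappa$, which resemble the effective-gap scheme of Sagiv and Weinstein, and reach small $\kappa$ through the complex $\kappa$-plane.
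\end{abstract}

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{eq:AD}
\partial_t\theta+u(t,x)\cdot\nabla\theta=\kappa\Delta\theta,\qquad \theta(0)=\theta_0,\qquad \int_\Omega\theta_0=0 .
\end{equation}
The domain $\Omega$ is a compact connected Riemannian manifold of dimension $d\ge2$, for instance a torus or a smooth bounded region of $\R^d$. If there is a boundary, $\theta$ satisfies the Neumann condition. The velocity $u$ is prescribed, incompressible and tangent to the boundary, and $\kappa>0$ is the diffusivity. Every solution decays at least exponentially in $L^2$. \emph{Our aim is to bound this decay from the other side, without assuming any structure or randomness of the flow.}

\subsection{Stirring, diffusion and the Batchelor scale}

Stirring draws the scalar into thin filaments, which diffusion then erases; see, e.g., \cite{CKRZ,FI}. The energy identity ties the decay to the filament width $\ell$:
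\begin{equation}\label{eq:Dt}
D_t(\kappa):=\log\frac{\|\theta_0\|}{\|\theta(t)\|}=\kappa\int_0^t\frac{ds}{\ell(s)^2},\qquad
\ell(t):=\frac{\|\theta(t)\|}{\|\nabla\theta(t)\|}.
\end{equation}
Here and below $\|\cdot\|$ is the $L^2$ norm. We define the decay rate by
\begin{equation}\label{eq:gamma}
\gamma(\kappa;\theta_0):=\liminf_{t\to\infty}\frac{D_t(\kappa)}{t},
\end{equation}
and call the decay \emph{superexponential} if this rate is infinite.

Since Batchelor \cite{Ba}, diffusion has been expected to stop the thinning at a definite width. Miles and Doering \cite{MD} proposed, on numerical evidence, that this limitation applies to all incompressible flows. Under the energy constraint $\|u(t)\|\le U$, their prediction for small $\kappa$ is
\begin{equation}\label{eq:MD}
\ell\gtrsim\kappa/U,\qquad \gamma\lesssim U^2/\kappa .
\end{equation}
For general bounded flows the known estimate is far weaker: $D_t$ grows at most exponentially in $t$ \cite{MD,Po}. Rowan \cite{Ro} showed that this growth is attained, for $\kappa=1$, by a bounded flow on $\T^2$ and a smooth datum. So \eqref{eq:MD} cannot hold for every flow and every diffusivity. His work leaves open in what generality it does hold, and he asks whether one flow can make \emph{all} data decay superexponentially.

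\subsection{Time-periodic flows and the monodromy operator}\label{sec:intro-per}

Write $\theta(t)=S_\kappa(t)\theta_0$. When $u$ has period $T$ in time, the evolution is described by the monodromy operator $M_\kappa=S_\kappa(T)$, which is compact. If $M_\kappa v=e^{-zT}v$, then $S_\kappa(t)v=e^{-zt}p(t)$ with $p$ periodic. Such Floquet solutions are the \emph{strange eigenmodes} seen in simulations \cite{Pi} and experiments \cite{RHG} on two-dimensional flows.

One expects every solution to be asymptotic to a combination of them. Compactness does not imply this, since a compact operator need not have any non-zero eigenvalue. An example is Arnold's cat map alternated with diffusion \cite{FI}. What is needed is the \emph{completeness} of the root vectors (generalized eigenvectors) of $M_\kappa^*$. Completeness of Floquet solutions is a long-standing problem for parabolic equations in more than one space dimension; see \cite[Chapter 5]{Ku} and the introduction of \cite{Gu}.

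\subsection{What is proved here}

Our estimates for large $\kappa$ resemble an idea of Sagiv and Weinstein \cite{SW}. They treat a Schr\"odinger equation with the slow, weak forcing $2i\varepsilon A(\varepsilon t)\cdot\nabla$. Band-limited data follow an effective equation, whose monodromy operator has a spectral gap. The full evolution does not preserve band-limited data and is not expected to have a gap. Even so, the gap of the effective model constrains the band-limited part of the true states. They call this an \emph{effective gap}.

In the variables $s=\kappa t$ and $\varepsilon=1/\kappa$, equation \eqref{eq:AD} has forcing of the same form:
\begin{equation}\label{eq:slow}
\partial_s\theta=\Delta\theta-\varepsilon\,u(\varepsilon s,x)\cdot\nabla\theta .
\end{equation}
For us the relevant gap is a disc around the multiplier $0$, which corresponds to infinitely fast decay. The compact operator $M_\kappa$ never has such a gap. The effective monodromy operator on band-limited functions always has one.

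The comparison between the two is useful only for small $\varepsilon$, whereas mixing takes place at large $\varepsilon$. We connect these regimes by noting that $S_\kappa(t)$ is a holomorphic family of contractions on the whole half-plane $\re\kappa>0$. The outcome is as follows.

\emph{For every flow of bounded energy and every datum, superexponential decay is confined to a set of diffusivities of zero capacity, and \eqref{eq:MD} holds at all but a small fraction of diffusivities (Theorem \ref{thm:A}). Outside a set of zero capacity all Lyapunov exponents are finite (Theorem \ref{thm:B}). If the flow is two-dimensional and time-periodic, then outside such a set the strange eigenmodes are complete, and no datum at all decays superexponentially (Theorem \ref{thm:C}).}

In physical terms, a stirring protocol can beat the rate $U^2/\kappa$ by a large factor $A$ only on a set of diffusivities whose relative size is exponentially small in $A$. A protocol designed without precise knowledge of $\kappa$ is therefore diffusion-limited, however well it is adapted to the datum.

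The argument has four steps.
\begin{enumerate}
\item Propositions \ref{prop:cone} and \ref{prop:det}: for large $\kappa$, band-limited data and band-limited volumes decay essentially as they do in the effective dynamics.
\item Lemma \ref{lem:transfer}: a lower bound at a large diffusivity $\kappa_0$ passes to a smaller $\kappa$. The exponent is multiplied by $\kappa_0/\kappa$ and by a weight that is rarely large. This is the source of the rate $U^2/\kappa$.
\item Lemma \ref{lem:sigma}: averaged over the band limit, the flow adds only $O(N/\kappa)$ to the sum of the first $N$ decay rates. The averaging replaces gap conditions on the Laplacian.
\item Lemma \ref{lem:incomplete}: if the Floquet solutions were incomplete, the flow would add much more than the $N$-th eigenvalue of the Laplacian. In two dimensions this contradicts step 3.
\end{enumerate}

\subsection{Earlier work and remarks}

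\paragraph{Lower bounds for special flows.} For smooth steady flows, exponential lower bounds come from elliptic spectral theory \cite{Ag}. An and Xu \cite{AX} prove them for bounded shear flows and for time-periodic flows of sufficiently high frequency. For the two-dimensional Navier--Stokes equations with non-degenerate stochastic forcing, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} bound the slowest decay rate by $C_q\kappa^{-q}$ for every $q>3$ and every $\kappa\le1$. For white-in-time flows see \cite{St}. These results hold at a prescribed diffusivity and use the structure of the flow. Ours give up a small set of diffusivities and use no structure.

\paragraph{Strange eigenmodes.} Liu and Haller \cite{LH} construct strange eigenmodes on an inertial manifold, under a gap condition on the spectrum of the Laplacian. For a general bounded drift, the standard condition of this kind asks for consecutive eigenvalues with $\kappa(\mu_{N+1}-\mu_N)\gtrsim\|u\|_{L^\infty}\sqrt{\mu_N}$. On $\T^2$ no gap is this wide once $\kappa$ is small. We know of no earlier completeness theorem that applies to every time-periodic two-dimensional flow.

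\paragraph{Origin of the tools.} The comparison with effective dynamics has an analogue in \cite{SW}, although no theorem of that paper is used. Bounding Lyapunov exponents by subharmonicity in a parameter is due to Herman \cite{He}. The closest technique is that of Denisov \cite{De}, who makes the coefficient of the Laplacian complex in time-dependent Schr\"odinger equations, and uses the behavior at infinity to obtain results for almost every real value. Analyticity in the P\'eclet number also underlies the bounds of Avellaneda and Majda \cite{AM} on effective diffusivities. Proposition \ref{prop:cone} is the usual cone estimate of inertial manifold theory \cite{Te}, and the use of volumes follows Constantin and Foias \cite{CF}. Lemma \ref{lem:transfer} is a minimum modulus estimate of Cartan type. Lemma \ref{lem:incomplete} is in the spirit of Liv\v{s}ic's trace criterion for completeness \cite{GK}.

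\paragraph{What is not proved.} Miles and Doering also predict a rate independent of $\kappa$ under a constraint on $\nabla u$. We do not prove this, and Proposition \ref{prop:sharp} shows that it fails in the generality of Theorem \ref{thm:A}. Completeness is obtained only for $d=2$. For $d\ge3$ we obtain infinitely many strange eigenmodes and their Weyl law.

\subsection{Plan of the paper}
Section \ref{sec:prelim} reviews the evolution and its action on volumes. Section \ref{sec:eff} introduces the effective dynamics, and Section \ref{sec:transfer} the transfer lemma. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:mainpf}. The remaining proofs follow: the transfer lemma in Section \ref{sec:transferpf}, the comparison with the effective dynamics in Section \ref{sec:effpf}, and the optimality of the rate in Section \ref{sec:sharp}. Appendix \ref{ap:wp} contains the standard parabolic theory.

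\subsection{Notation and conventions}
\begin{itemize}
\item $\Omega$ is smooth, with smooth or empty boundary. $\cH$ is the space of complex mean-zero functions in $L^2(\Omega)$, with inner product antilinear in the first argument, and $\cV=H^1(\Omega)\cap\cH$.
\item $L=-\Delta$ on $\cH$ has eigenvalues $0<\mu_1\le\mu_2\le\cdots$ and real orthonormal eigenfunctions $\phi_j$. We put $m_N=\mu_1+\dots+\mu_N$ and $\cN(E)=\#\{j:\mu_j\le E\}$. Weyl's law states that $\cN(E)\sim c_\Omega E^{d/2}$.
\item A \emph{flow} is a real measurable vector field $u$, bounded on $[0,t]\times\Omega$ for each $t$, such that $\int_\Omega u(t)\cdot\nabla f=0$ for all $t$ and all $f$ smooth up to the boundary.
\item The operator $B(t)=u(t)\cdot\nabla$ maps $\cV$ to $\cH$, and $\langle f,Bg\rangle=-\langle Bf,g\rangle$. In particular $\langle\phi_j,B\phi_j\rangle=0$.
\item For a compact operator $M$, the singular values are $s_1\ge s_2\ge\cdots$. The non-zero eigenvalues $\lambda_1,\lambda_2,\dots$ are listed by decreasing modulus with algebraic multiplicity, followed by zeros if there are finitely many.
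\item $|F|$ is the Lebesgue measure of $F\subset\R$. A statement holds for \emph{quasi-every} $\kappa$ if it holds outside a Borel set of zero logarithmic capacity. Such sets have Hausdorff dimension zero.
\end{itemize}

\section{The evolution of scalars and of volumes}\label{sec:prelim}

\subsection{Complex diffusivity}

We write \eqref{eq:AD} as $\theta'=-\kappa L\theta-B(t)\theta$ and allow $\re\kappa>0$. The following facts are standard; see Appendix \ref{ap:wp}.

\begin{proposition}\label{prop:wp}
Let $u$ be a flow, $t>0$ and $\re\kappa>0$.
\begin{enumerate}
\item[(i)] For $\theta_0\in\cH$ there is a unique solution in $L^2(0,t;\cV)\cap H^1(0,t;\cV')\subset C([0,t];\cH)$. The operator $S_\kappa(t)$ is a contraction on $\cH$ and is holomorphic in $\kappa$.
\item[(ii)] $S_\kappa(t)$ maps $\cH$ to $\cV$, with a bound depending only on $t$, $\kappa$ and $\sup_{[0,t]\times\Omega}|u|$. In particular it is compact on $\cH$. If $\theta_0\in\cV$, then $\theta\in H^1(0,t;\cH)\cap L^2(0,t;D(L))$.
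\item[(iii)] For real $\kappa$, both $S_\kappa(t)$ and $S_\kappa(t)^*$ are injective.
\end{enumerate}
\end{proposition}

\subsection{Volumes and Lyapunov exponents}

The exterior power $\wedge^N\cH$ has the inner product
$\langle f_1\wedge\dots\wedge f_N,\,g_1\wedge\dots\wedge g_N\rangle=\det(\langle f_i,g_j\rangle)$.
For compact $M$ one has $\|\wedge^NM\|=s_1\cdots s_N$, and the norm is attained on a product of orthonormal vectors.

Let $\bL\ge0$ be the self-adjoint operator that multiplies the basis vector $\phi_{j_1}\wedge\dots\wedge\phi_{j_N}$, $j_1<\dots<j_N$, by $\mu_{j_1}+\dots+\mu_{j_N}-m_N$. On products of elements of $\cV$ define
$$\bB(t)(f_1\wedge\dots\wedge f_N)=\sum_{i=1}^N f_1\wedge\dots\wedge B(t)f_i\wedge\dots\wedge f_N .$$
Like $B(t)$, this operator is skew-symmetric. The same formula with $L$ in place of $B(t)$ gives $\bL+m_N$ on products of elements of $D(L)$.

For $f_1,\dots,f_N\in\cV$ set $\Theta(t)=e^{\kappa m_Nt}\,S_\kappa(t)f_1\wedge\dots\wedge S_\kappa(t)f_N$. By Proposition \ref{prop:wp}(ii) and the product rule, $\Theta$ is absolutely continuous and
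\begin{equation}\label{eq:Theta}
\Theta'=-\kappa\bL\Theta-\bB\Theta\quad\text{a.e.},\qquad
\|\Theta(t)\|^2+2\re\kappa\int_0^t\|\bL^{1/2}\Theta\|^2\,ds=\|\Theta(0)\|^2 .
\end{equation}
Since $\cV$ is dense in $\cH$, it follows that
\begin{equation}\label{eq:upper}
\|\wedge^NS_\kappa(t)\|\le e^{-(\re\kappa)\,m_Nt}.
\end{equation}

For $\kappa>0$ we define the decay rate of $N$-dimensional volumes, and its \emph{excess} over pure diffusion, by
\begin{equation}\label{eq:Gamma}
\Gamma_N(\kappa)=\liminf_{t\to\infty}\frac1t\log\frac1{\|\wedge^NS_\kappa(t)\|},\qquad
\cE_N(\kappa)=\Gamma_N(\kappa)-\kappa m_N\in[0,\infty],
\end{equation}
with $\Gamma_0=\cE_0=0$. When the Lyapunov exponents exist, $-\Gamma_N$ is the sum of the first $N$ of them. All singular values are at most $1$, so $\Gamma_N$ is non-decreasing in $N$. The norms in \eqref{eq:Dt} and \eqref{eq:Gamma} are non-increasing in $t$. Hence the lower limits may be taken along the multiples of any fixed time step, and $\gamma(\cdot\,;\theta_0)$ and $\Gamma_N$ are Borel functions of $\kappa$.

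For a $T$-periodic flow let $\gamma_j(\kappa)=-T^{-1}\log|\lambda_j(M_\kappa)|\in(0,\infty]$. Every compact operator satisfies $|\lambda_j(M)|=\lim_ns_j(M^n)^{1/n}$ \cite{Ko}. Therefore
\begin{equation}\label{eq:floq}
\Gamma_N(\kappa)=\gamma_1(\kappa)+\dots+\gamma_N(\kappa).
\end{equation}

\section{Effective dynamics for band-limited scalars}\label{sec:eff}

Call $N\ge1$ a \emph{band limit} if $\delta_N:=\mu_{N+1}-\mu_N>0$. No lower bound on $\delta_N$ is assumed, and every non-zero value of $\cN$ is a band limit. Let $\Pi_N$ be the orthogonal projection onto the span of $\phi_1,\dots,\phi_N$, and put
$$c_N=\max_{x\in\Omega}\Big(\sum_{i\le N}|\nabla\phi_i(x)|^2\Big)^{1/2}.$$

\subsection{The gap of the effective dynamics}

The effective equation is the compression of \eqref{eq:AD} to band-limited functions:
$$\alpha'=-\kappa L\alpha-\Pi_NB(t)\alpha,\qquad \alpha(t)\in\Pi_N\cH .$$
Let $S^{\rm eff}_\kappa(t)$ be its propagator. The matrix $\Pi_NB\Pi_N$ is skew-symmetric with zero trace. For $\kappa>0$, the energy identity and Liouville's formula give
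\begin{equation}\label{eq:effgap}
\|S^{\rm eff}_\kappa(t)\alpha_0\|\ge e^{-\kappa\mu_Nt}\|\alpha_0\|,\qquad \det S^{\rm eff}_\kappa(t)=e^{-\kappa m_Nt}.
\end{equation}
In the periodic case, the effective monodromy operator thus has no spectrum in the disc $|\lambda|<e^{-\kappa\mu_NT}$, whatever the flow.

\subsection{Comparison with the full dynamics}

Each statement in \eqref{eq:effgap} has a counterpart for \eqref{eq:AD} when $\kappa$ is large. Both are proved in Section \ref{sec:effpf}.

\begin{proposition}\label{prop:cone}
Let $N$ be a band limit, let $\sup_t\|u(t)\|\le U$, and let $\kappa>0$ satisfy $\kappa\delta_N\ge2c_NU$. If $\|(I-\Pi_N)\theta_0\|\le\frac12\|\theta_0\|$, then
$$\|\Pi_NS_\kappa(t)\theta_0\|\ge2^{-1/2}e^{-\kappa\mu_{N+1}t}\|\theta_0\|,\qquad t\ge0 .$$
\end{proposition}

To compare volumes, let $\Phi=\phi_1\wedge\dots\wedge\phi_N$ and consider
\begin{equation}\label{eq:a}
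a_t(\kappa)=e^{\kappa m_Nt}\big\langle\Phi,\wedge^NS_\kappa(t)\Phi\big\rangle
=\frac{\det\big(\Pi_NS_\kappa(t)|_{\Pi_N\cH}\big)}{\det S^{\rm eff}_\kappa(t)} .
\end{equation}
This function is holomorphic for $\re\kappa>0$, and $|a_t|\le1$ there by \eqref{eq:upper}. The coupling across the band limit is measured by
\begin{equation}\label{eq:sigma}
\sigma_N(t)^2=\sum_{i\le N<j}\frac{|\langle\phi_j,B(t)\phi_i\rangle|^2}{\mu_j-\mu_i},\qquad
\Sigma_N(t)=\int_0^t\sigma_N(s)^2\,ds,\qquad \sigma_0=0 .
\end{equation}

\begin{proposition}\label{prop:det}
For every flow, every band limit $N$ and all $t,\kappa>0$,
$$|a_t(\kappa)-1|\le\Sigma_N(t)/\kappa .$$
\end{proposition}

The denominators in \eqref{eq:sigma} can be small, but they cancel when we average over the band limit.

\begin{lemma}[Averaging over the band limit]\label{lem:sigma}
For every band limit, $\sigma_N(t)^2\le c_N^2\delta_N^{-1}\|u(t)\|^2$. For every $\Lambda>0$,
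$$\int_0^\Lambda\sigma_{\cN(E)}(t)^2\,dE\le\|u(t)\|_{L^\infty}^2\,\Lambda\,\cN(\Lambda).$$
\end{lemma}

\begin{proof}
The first bound follows from Bessel's inequality and $\sum_{i\le N}\|B\phi_i\|^2\le c_N^2\|u\|^2$. For the second, the pair $(i,j)$ occurs in $\sigma_{\cN(E)}^2$ exactly when $\mu_i\le E<\mu_j$. This interval has length $\mu_j-\mu_i$. The integral is therefore at most
$$\sum_{\mu_i\le\Lambda}\sum_j|\langle\phi_j,B\phi_i\rangle|^2=\sum_{\mu_i\le\Lambda}\|u\cdot\nabla\phi_i\|^2\le\|u\|_{L^\infty}^2\sum_{\mu_i\le\Lambda}\mu_i ,$$
and the last sum is at most $\Lambda\cN(\Lambda)$.
\end{proof}

\section{From large to small diffusivity}\label{sec:transfer}

A bounded holomorphic function may have zeros, so a lower bound at one point cannot pass to all other points. The loss is described by the following functions.

\begin{definition}
A \emph{logarithmic weight} is a function $Y:(0,\infty)\to[1,\infty]$ of the form
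$$Y(\kappa)=1+2\sum_n\rho_n\log\Big(1+\frac{2\kappa}{|\kappa-\zeta_n|}\Big),\qquad \zeta_n\in\C,\quad \rho_n>0,\quad \sum_n\rho_n\le1 .$$
The sum may be empty, finite or countable.
\end{definition}

\begin{lemma}[Transfer lemma]\label{lem:transfer}
Let $f$ be holomorphic with $|f|\le1$ on $\re\kappa>0$, and let $f(\kappa_0)\ne0$ for some $\kappa_0>0$. There is a logarithmic weight $Y$ such that
$$\log\frac1{|f(\kappa)|}\le Y(\kappa)\,\frac{\kappa_0}{\kappa}\,\log\frac1{|f(\kappa_0)|},\qquad 0<\kappa\le\kappa_0 .$$
\end{lemma}

The proof is in Section \ref{sec:transferpf}. Next we show that logarithmic weights are rarely large. Call a Borel probability measure $\nu$ with compact support in $(0,\infty)$ a \emph{test measure} if
$$\sup_{\zeta\in\C}\int\log^+\frac1{|\kappa-\zeta|}\,d\nu(\kappa)<\infty .$$
A Borel set of positive capacity contains a compact set of positive capacity. By Frostman's theorem \cite[Theorem 3.3.4]{Ra}, the equilibrium measure $\nu$ of that compact set has $\int\log|\kappa-\zeta|^{-1}d\nu(\kappa)$ bounded above on $\C$, so it is a test measure. Thus \emph{a Borel subset of $(0,\infty)$ that is null for every test measure has zero capacity.}

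\begin{lemma}\label{lem:weights}
Let $Y$ be a logarithmic weight, or the pointwise lower limit of a sequence of logarithmic weights.
\begin{enumerate}
\item[(i)] For all $K,A>0$ we have $|\{\kappa\in[K,2K]:Y(\kappa)>A\}|\le9Ke^{-A/4}$.
\item[(ii)] For every test measure, $\int Y\,d\nu\le C_\nu$, where $C_\nu$ depends only on $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a logarithmic weight and $\kappa\in[K,2K]$. Convexity of the exponential and the inequality $\sqrt{1+x}\le1+\sqrt x$ give
$$e^{Y(\kappa)/4}\le e^{1/4}\Big(1+2\sum_n\rho_n\sqrt{K/|\kappa-\zeta_n|}\Big).$$
The mean of $\sqrt{K/|\kappa-\zeta|}$ over $[K,2K]$ is at most $\int_{-1/2}^{1/2}|x|^{-1/2}dx=2\sqrt2$. Hence
$$\frac1K\int_K^{2K}e^{Y/4}\,d\kappa\le e^{1/4}(1+4\sqrt2)<9 .$$
The bound in (ii) follows from $\log(1+2\kappa/r)\le\log(1+2\kappa)+\log^+(1/r)$. Both integral bounds pass to lower limits by Fatou's lemma, and Markov's inequality gives (i).
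\end{proof}

\section{Main results; diffusion-limited mixing}\label{sec:main}

The first theorem is the law \eqref{eq:MD}. Recall $D_t$ and $\gamma$ from \eqref{eq:Dt} and \eqref{eq:gamma}.

\begin{theorem}\label{thm:A}
Let $0\ne\theta_0\in\cH$. There is a constant $C$, depending only on $\Omega$ and $\theta_0$, such that the following holds for every $U\ge0$ and every flow with $\sup_t\|u(t)\|\le U$. Write $r(\kappa)=\kappa+U^2/\kappa$.
\begin{enumerate}
\item[(a)] For all $t,K,A>0$,
$$\big|\big\{\kappa\in[K,2K]:\ D_t(\kappa)>CA\,\big(1+U/\kappa+r(\kappa)\,t\big)\big\}\big|\le9Ke^{-A/4}.$$
\item[(b)] $\gamma(\kappa;\theta_0)<\infty$ for quasi-every $\kappa>0$. Moreover, for all $K,A>0$,
$$\big|\big\{\kappa\in[K,2K]:\ \gamma(\kappa;\theta_0)>CA\,r(\kappa)\big\}\big|\le9Ke^{-A/4}.$$
\item[(c)] For almost every $\kappa>0$,
$$\limsup_{t\to\infty}\frac{D_t(\kappa)}{t\log\log t}\le10\,C\,r(\kappa).$$
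\end{enumerate}
\end{theorem}

By \eqref{eq:Dt}, part (b) also gives the predicted filament width. Outside the set in (b),
$$\liminf_{t\to\infty}\frac1t\int_0^t\frac{ds}{\ell(s)^2}\le CA\Big(1+\frac{U^2}{\kappa^2}\Big).$$
Part (c) controls all large times. For almost every $\kappa$ it replaces the double exponential lower bound on $\|\theta(t)\|$ by $\exp(-C't\log\log t)$.

The constant must depend on $\theta_0$, as the case $u=0$ shows. The exceptional set can be non-empty, by \cite[Theorem 1.1]{Ro}. The rate cannot be improved either, even for smooth steady flows.

\begin{proposition}\label{prop:sharp}
There are a closed three-manifold $\Omega$ of volume one, a smooth divergence-free unit vector field $e$ and a datum $\theta_0\ne0$ such that, for the flow $u=Ue$,
$$\gamma(\kappa;\theta_0)\ge\frac{U^2}{4\kappa}\qquad\text{for all }U,\kappa>0 .$$
\end{proposition}

The second theorem covers the whole Lyapunov spectrum. Its first part needs only a bound on the mean energy.

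\begin{theorem}\label{thm:B}
Let $u$ be a flow with $\bar U^2:=\liminf_{t\to\infty}t^{-1}\int_0^t\|u(s)\|^2ds<\infty$. For a band limit $N$ put
$$\bar\sigma_N^2:=\liminf_{t\to\infty}\Sigma_N(t)/t\ \le\ c_N^2\delta_N^{-1}\bar U^2 .$$
\begin{enumerate}
\item[(a)] For quasi-every $\kappa>0$, all the $\Gamma_N(\kappa)$ are finite. For every band limit $N$ and all $K,A>0$,
$$\big|\big\{\kappa\in[K,2K]:\ \Gamma_N(\kappa)>\kappa m_N+A\,\bar\sigma_N^2/\kappa\big\}\big|\le9Ke^{-A/4}.$$
\item[(b)] If $u$ is bounded on $[0,\infty)\times\Omega$, then $\lim_{N\to\infty}\Gamma_N(\kappa)/(\kappa m_N)=1$ for quasi-every $\kappa>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
If all data decay superexponentially at some $\kappa$, then the uniform boundedness principle gives $\Gamma_1(\kappa)=\infty$. So a universal superexponential dissipator, as asked for in \cite{Ro}, can work only on a set of diffusivities of zero capacity if its mean energy is finite.
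\end{remark}

\begin{remark}
Let $u$ be a stationary ergodic random flow with $\mathbb E\|u(0)\|^2<\infty$. For each $\kappa$, Kingman's theorem shows that $\Gamma_N(\kappa)$ is almost surely a non-random limit. By Fubini's theorem these limits obey the measure estimate in (a). The slowest decay rate is thus $O(\kappa^{-1})$ for most small $\kappa$, with no non-degeneracy assumption. This may be compared with the bound $C_q\kappa^{-q}$, $q>3$, which \cite{HPRY} prove for their model at every $\kappa\le1$.
\end{remark}

For periodic flows in two dimensions, a single exceptional set serves all data.

\begin{theorem}\label{thm:C}
Let $u$ be a $T$-periodic flow. For quasi-every $\kappa>0$ the following statements hold.
\begin{enumerate}
\item[(a)] $M_\kappa$ has infinitely many non-zero eigenvalues, and $\gamma_j(\kappa)/(\kappa\mu_j)\to1$ as $j\to\infty$.
\item[(b)] If $d=2$, the root vectors of $M_\kappa$ span a dense subspace of $\cH$, and so do those of $M_\kappa^*$.
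\item[(c)] If $d=2$, then for every $0\ne\theta_0\in\cH$ there are a finite $\gamma$, an integer $k\ge0$ and a non-zero finite sum $v$ of eigenvectors of $M_\kappa$, with eigenvalues of modulus $e^{-\gamma T}$, such that
$$\theta(t)=t^kS_\kappa(t)v+o(t^ke^{-\gamma t})\quad\text{in }\cH\text{ as }t\to\infty .$$
For large $t$, the ratio $\|\theta(t)\|/(t^ke^{-\gamma t})$ stays between two positive constants, and $\ell(t)$ is bounded away from zero.
\end{enumerate}
\end{theorem}

\section{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}\label{sec:mainpf}

\subsection{Proof of Theorem \ref{thm:A}}

Choose a band limit $N$ with $\|(I-\Pi_N)\theta_0\|\le\frac12\|\theta_0\|$, and set $b=2c_N/\delta_N$. These choices depend only on $\Omega$ and $\theta_0$. Fix $t,K>0$ and let $\kappa_0=2K+bU$.

Proposition \ref{prop:cone} applies at $\kappa_0$. Let $g$ be the unit vector in the direction of $\Pi_NS_{\kappa_0}(t)\theta_0$, and put
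$$f(\kappa)=\langle g,S_\kappa(t)\theta_0\rangle/\|\theta_0\| .$$
Then $f$ is holomorphic, $|f|\le1$ on $\re\kappa>0$, and $\log(1/|f(\kappa_0)|)\le1+\kappa_0\mu_{N+1}t$. For real $\kappa$ we also have $D_t(\kappa)\le\log(1/|f(\kappa)|)$.

If $\kappa\in[K,2K]$, then $\kappa\le\kappa_0\le2\kappa+bU$, and therefore
$$\frac{\kappa_0}{\kappa}\,(1+\kappa_0\mu_{N+1}t)\le2+\frac{bU}{\kappa}+\mu_{N+1}\Big(8\kappa+\frac{2b^2U^2}{\kappa}\Big)t .$$
Lemma \ref{lem:transfer} now provides a logarithmic weight $Y_{t,K}$ such that
\begin{equation}\label{eq:key}
D_t(\kappa)\le C\,Y_{t,K}(\kappa)\,\big(1+U/\kappa+r(\kappa)\,t\big),\qquad \kappa\in[K,2K],
\end{equation}
where $C$ depends only on $b$ and $\mu_{N+1}$. Part (a) follows from Lemma \ref{lem:weights}(i).

Divide \eqref{eq:key} by $t$ and let $t\to\infty$ through the integers. This gives
$$\gamma(\kappa;\theta_0)\le C\,r(\kappa)\liminf_{n\to\infty}Y_{n,K}(\kappa),\qquad\kappa\in[K,2K].$$
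Lemma \ref{lem:weights}(i) yields the measure estimate in (b). By Lemma \ref{lem:weights}(ii), the set $\{\gamma=\infty\}\cap[K,2K]$ is null for every test measure. Taking the union over $K\in2^{\Z}$ completes (b).

For (c), apply (a) with $t=2^n$ and $A=5\log n$. Since $\sum n^{-5/4}<\infty$, the Borel--Cantelli lemma shows that for almost every $\kappa$ and all large $n$,
$$D_{2^n}(\kappa)\le5C\log n\,\big(1+U/\kappa+2^nr(\kappa)\big).$$
For $2^{n-1}\le t\le2^n$ we have $D_t\le D_{2^n}$, $2^n\le2t$ and $\log n\sim\log\log t$. This proves (c). \qed

\subsection{Proof of Theorem \ref{thm:B}}

The bound on $\bar\sigma_N$ is contained in Lemma \ref{lem:sigma}. Fix a band limit $N$ and choose $t_n\to\infty$ with $\Sigma_N(t_n)/t_n\to\bar\sigma_N^2$. By Proposition \ref{prop:det}, for each $n$ there is $\kappa_n\ge n$ so large that
$$\kappa_n\log\frac1{|a_{t_n}(\kappa_n)|}\le\Sigma_N(t_n)+1 .$$
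Apply Lemma \ref{lem:transfer} to $a_{t_n}$ at the point $\kappa_n$. In view of \eqref{eq:a}, we obtain logarithmic weights $Y_n$ such that, for $0<\kappa\le n$,
$$\log\frac1{\|\wedge^NS_\kappa(t_n)\|}-\kappa m_Nt_n\le\log\frac1{|a_{t_n}(\kappa)|}\le Y_n(\kappa)\,\frac{\Sigma_N(t_n)+1}{\kappa}.$$
Consequently, for every $\kappa>0$,
\begin{equation}\label{eq:excess}
\kappa\,\cE_N(\kappa)\le\liminf_{n\to\infty}\,Y_n(\kappa)\,\frac{\Sigma_N(t_n)+1}{t_n}.
\end{equation}
The right side is at most $A\bar\sigma_N^2$ wherever $\liminf Y_n\le A$. Lemma \ref{lem:weights}(i) then gives the measure estimate in (a). By Fatou's lemma and Lemma \ref{lem:weights}(ii), every test measure satisfies
\begin{equation}\label{eq:sumrule}
\int\kappa\,\cE_N(\kappa)\,d\nu(\kappa)\le C_\nu\,\bar\sigma_N^2 ,
\end{equation}
with $C_\nu$ independent of $N$. So $\Gamma_N$ is finite quasi-everywhere for each band limit. Band limits are unbounded and $\Gamma_N$ is monotone in $N$, which proves (a).

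For (b), and for Theorem \ref{thm:C}, we average the excess over the band limit:
$$I_\Lambda(\kappa)=\int_0^\Lambda\cE_{\cN(E)}(\kappa)\,dE .$$

\begin{proposition}\label{prop:I}
If $u$ is bounded on $[0,\infty)\times\Omega$, then for quasi-every $\kappa>0$,
\begin{equation}\label{eq:good}
\liminf_{\Lambda\to\infty}\frac{I_\Lambda(\kappa)}{\Lambda^{1+d/2}}<\infty
\qquad\text{and}\qquad
I_\Lambda(\kappa)=O\big(\Lambda^{1+d/2}\log^2\Lambda\big)\ \text{ as }\Lambda\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu$ be a test measure, and set $\bar\sigma_0=0$. By \eqref{eq:sumrule}, Fatou's lemma and Lemma \ref{lem:sigma},
$$\int\kappa\,I_\Lambda(\kappa)\,d\nu(\kappa)\le C_\nu\int_0^\Lambda\bar\sigma_{\cN(E)}^2\,dE\le C_\nu\|u\|_{L^\infty}^2\,\Lambda\,\cN(\Lambda).$$
By Weyl's law, the Borel functions $g_n=2^{-n(1+d/2)}I_{2^n}$ are therefore bounded in $L^1(\nu)$. Hence $\liminf g_n<\infty$ and $\sum n^{-2}g_n<\infty$ hold $\nu$-almost everywhere. As $\nu$ is arbitrary, they hold quasi-everywhere. Since $I_\Lambda$ is non-decreasing in $\Lambda$, they imply \eqref{eq:good}.
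\end{proof}

Let $\kappa$ satisfy \eqref{eq:good}, and fix $0<\eta\le1$. For each $N$ there is $E\in[\mu_N,(1+\eta)\mu_N]$ with
$$\cE_{\cN(E)}\le\frac{I_{2\mu_N}}{\eta\mu_N}=O\big(\mu_N^{d/2}\log^2\mu_N\big)=o(m_N),$$
because $m_N$ is of order $\mu_N^{1+d/2}$. Since $\cN(E)\ge N$,
$$\kappa m_N\le\Gamma_N\le\Gamma_{\cN(E)}\le\kappa\,m_{\cN((1+\eta)\mu_N)}+o(m_N).$$
By Weyl's law, $m_{\cN((1+\eta)\mu_N)}/m_N\to(1+\eta)^{1+d/2}$. Letting $N\to\infty$ and then $\eta\to0$ proves (b). \qed

\subsection{Proof of Theorem \ref{thm:C}}

A periodic flow is bounded, so Proposition \ref{prop:I} applies. Fix $\kappa$ satisfying \eqref{eq:good}, and write $M=M_\kappa$.

\paragraph{Part (a).} We have just shown that $\Gamma_N\sim\kappa m_N\sim cN^{1+2/d}$ for some $c>0$. By \eqref{eq:floq}, all the $\gamma_j$ are finite. They are non-decreasing, so for $0<\eta<1$ and $p=\lfloor\eta N\rfloor\ge1$,
$$\frac{\Gamma_N-\Gamma_{N-p}}{p}\le\gamma_N\le\frac{\Gamma_{N+p}-\Gamma_N}{p}.$$
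Letting $N\to\infty$ and then $\eta\to0$ gives $\gamma_N\sim c(1+2/d)N^{2/d}\sim\kappa\mu_N$.

\paragraph{Part (b).} The following lemma says that directions missed by the root vectors contribute volume that the eigenvalues do not account for.

\begin{lemma}\label{lem:incomplete}
Let $M$ be a compact operator with infinitely many non-zero eigenvalues, and let $M^*$ be injective. Suppose that the root vectors of these eigenvalues do not span a dense subspace. Then for every $n\ge1$ there is $\beta_n>0$ such that
$$\|\wedge^{N+n}M\|\ge\beta_n\,|\lambda_1\cdots\lambda_N|\qquad\text{for all }N\ge0 .$$
\end{lemma}

We first deduce (b). Suppose that the root vectors of $M$, or those of $M^*$, are incomplete. Both operators are injective, and they have the same singular values and conjugate eigenvalues. In either case the lemma, \eqref{eq:upper} and \eqref{eq:floq} give $e^{-\kappa m_{N+n}T}\ge\beta_ne^{-\Gamma_NT}$. Hence
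$$\cE_N\ge\kappa(m_{N+n}-m_N)+T^{-1}\log\beta_n\ge\kappa\,n\,\mu_{N+1}+T^{-1}\log\beta_n .$$
Take $N=\cN(E)$, so that $\mu_{N+1}>E$, and integrate over $0<E<\Lambda$. We find
$$\liminf_{\Lambda\to\infty}\frac{I_\Lambda}{\Lambda^2}\ge\frac{\kappa n}{2}\qquad\text{for every }n .$$
For $d=2$ this contradicts the first statement in \eqref{eq:good}.

\begin{proof}[Proof of Lemma \ref{lem:incomplete}]
Let $Z\ne\{0\}$ be the orthogonal complement of the root vectors. It is invariant under $M^*$. If $Z$ had finite dimension, it would contain an eigenvector $z$ of $M^*$, with an eigenvalue $\bar\lambda\ne0$. Let $P_\lambda$ be the Riesz projection of $M$ at $\lambda$. Then $P_\lambda^*z=z$, and so $\|z\|^2=\langle z,P_\lambda z\rangle=0$, which is impossible. Thus $Z$ has infinite dimension.

Choose orthonormal vectors $w_1,\dots,w_n\in Z$. The vectors $M^*w_i$ lie in $Z$ and are linearly independent. Let $w_1',\dots,w_n'$ be an orthonormal basis of their span. Then
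$$\beta_n:=\big|\det(\langle w_i,Mw_j'\rangle)\big|=\big|\det(\langle M^*w_i,w_j'\rangle)\big|>0 .$$

By the Jordan form, for each $N$ there is an $N$-dimensional invariant subspace, spanned by root vectors, on which $M$ has the eigenvalues $\lambda_1,\dots,\lambda_N$. Let $f_1,\dots,f_N$ be an orthonormal basis of it. The products
$$\Psi=f_1\wedge\dots\wedge f_N\wedge w_1\wedge\dots\wedge w_n,\qquad
\Psi'=f_1\wedge\dots\wedge f_N\wedge w_1'\wedge\dots\wedge w_n'$$
are unit vectors. Since $\langle w_i,Mf_j\rangle=0$, the number $\langle\Psi,\wedge^{N+n}M\,\Psi'\rangle$ is the determinant of a block triangular matrix. Its modulus is $\beta_n|\lambda_1\cdots\lambda_N|$.
\end{proof}

\paragraph{Part (c).} If $P_\lambda\theta_0=0$ for every non-zero eigenvalue $\lambda$, then $\theta_0$ is orthogonal to all root vectors of $M^*$. By (b) this does not happen. Let $e^{-\gamma T}$ be the largest modulus of an eigenvalue with $P_\lambda\theta_0\ne0$. In the rest of the proof, $\lambda$ ranges over the finitely many eigenvalues of this modulus.

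The vector $\theta_0-\sum_\lambda P_\lambda\theta_0$ lies in a spectral subspace on which $M$ has spectral radius less than $e^{-\gamma T}$. Let $k$ be the largest integer such that $(M-\lambda)^kP_\lambda\theta_0\ne0$ for some $\lambda$, and put
$$v_\lambda=\frac{(M-\lambda)^kP_\lambda\theta_0}{k!\,(\lambda T)^k},\qquad v=\sum_\lambda v_\lambda .$$
Then $Mv_\lambda=\lambda v_\lambda$. The binomial formula gives
$$M^n\theta_0=(nT)^kM^nv+o(n^ke^{-\gamma nT}).$$
For $t=nT+s$ with $0\le s<T$ we have $S_\kappa(t)=S_\kappa(s)M^n$. Applying the contraction $S_\kappa(s)$ yields the stated expansion.

The vector $e^{\gamma nT}S_\kappa(t)v$ belongs to the compact set
$$\Big\{S_\kappa(s)\sum_\lambda z_\lambda v_\lambda:\ 0\le s\le T,\ |z_\lambda|=1\Big\}.$$
This set does not contain $0$, because the non-zero $v_\lambda$ are linearly independent and $S_\kappa(s)$ is injective. The two-sided bound on $\|\theta(t)\|$ follows. Finally, Proposition \ref{prop:wp}(ii) and this bound give $\|\nabla\theta(t)\|\le C_1\|\theta(t-1)\|\le C_2\|\theta(t)\|$ for large $t$. \qed

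\section{Proof of the Transfer Lemma \ref{lem:transfer}}\label{sec:transferpf}

Put $F_0=\log(1/|f(\kappa_0)|)$. If $F_0=0$, then $f$ is constant and we take $Y=1$. Otherwise let $\zeta_n$ be the zeros of $f$, repeated according to multiplicity. By the factorization theorem of F.~Riesz \cite[Chapter II]{Ga}, $f$ is the Blaschke product of these zeros times a zero-free function of modulus at most one. Thus
\begin{equation}\label{eq:riesz}
\log\frac1{|f(\kappa)|}=h(\kappa)+\sum_nG(\kappa,\zeta_n),\qquad
G(\kappa,\zeta)=\log\Big|\frac{\kappa+\bar\zeta}{\kappa-\zeta}\Big|\ge0,
\end{equation}
where $h\ge0$ is harmonic in the half-plane. Let $0<\kappa\le\kappa_0$. Harnack's inequality for the half-plane gives
\begin{equation}\label{eq:harnack}
h(\kappa)\le\frac{\kappa_0}{\kappa}\,h(\kappa_0).
\end{equation}

To estimate $G$, fix $\zeta$ with $\re\zeta>0$ and set
$$q(\kappa)=1-e^{-2G(\kappa,\zeta)}=\frac{4\kappa\re\zeta}{|\kappa+\bar\zeta|^2}.$$
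The function $\kappa q(\kappa)=4\re\zeta/|1+\bar\zeta/\kappa|^2$ is increasing on $(0,\infty)$. For $x\ge0$ we have $1-e^{-x}\le x\le(1-e^{-x})(1+x)$. Therefore
$$2G(\kappa,\zeta)\le q(\kappa)\big(1+2G(\kappa,\zeta)\big),\qquad
q(\kappa)\le\frac{\kappa_0}{\kappa}\,q(\kappa_0)\le\frac{\kappa_0}{\kappa}\,2G(\kappa_0,\zeta).$$
Also $|\kappa+\bar\zeta|=|\kappa+\zeta|\le2\kappa+|\kappa-\zeta|$, so that $G(\kappa,\zeta)\le\log(1+2\kappa/|\kappa-\zeta|)$. Together these inequalities give
\begin{equation}\label{eq:green}
G(\kappa,\zeta)\le\frac{\kappa_0}{\kappa}\,G(\kappa_0,\zeta)\Big[1+2\log\Big(1+\frac{2\kappa}{|\kappa-\zeta|}\Big)\Big].
\end{equation}

Set $\rho_n=G(\kappa_0,\zeta_n)/F_0$. Evaluating \eqref{eq:riesz} at $\kappa_0$ shows that $h(\kappa_0)/F_0+\sum\rho_n=1$. Inserting \eqref{eq:harnack} and \eqref{eq:green} into \eqref{eq:riesz} proves the lemma. \qed

\section{Validity of the effective dynamics: proofs of Propositions \ref{prop:cone} and \ref{prop:det}}\label{sec:effpf}

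\subsection{Band-limited data}

Write $p=\Pi_N\theta$ and $q=\theta-p$, and let $J=\re\langle Bp,q\rangle$. Since $\|\nabla p\|_{L^\infty}\le c_N\|p\|$, we have $|J|\le c_NU\|p\|\|q\|$. By the skew-symmetry of $B$,
\begin{align*}
\tfrac12\tfrac{d}{dt}\|p\|^2&=-\kappa\|\nabla p\|^2+J\ \ge\ -\kappa\mu_N\|p\|^2+J,\\
\tfrac12\tfrac{d}{dt}\|q\|^2&=-\kappa\|\nabla q\|^2-J\ \le\ -\kappa\mu_{N+1}\|q\|^2-J .
\end{align*}
The difference $w=\|p\|^2-\|q\|^2$ therefore satisfies
$$w'+\kappa(\mu_N+\mu_{N+1})\,w\ge\kappa\delta_N\big(\|p\|^2+\|q\|^2\big)-4c_NU\|p\|\|q\|\ge0,$$
where the last step uses $\kappa\delta_N\ge2c_NU$. By hypothesis $w(0)\ge\frac12\|\theta_0\|^2$. Hence
$$\|p(t)\|^2\ge w(t)\ge\tfrac12e^{-2\kappa\mu_{N+1}t}\|\theta_0\|^2 ,$$
which is Proposition \ref{prop:cone}. \qed

\subsection{Band-limited volumes}

Let $\Theta$ be as in \eqref{eq:Theta}, with $\Theta(0)=\Phi$ and $\kappa>0$. Then $a_t=\langle\Phi,\Theta(t)\rangle$. Since $\bL\Phi=0$ and $\bB$ is skew-symmetric,
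$$\partial_ta_t=\langle\bB(t)\Phi,\Theta(t)\rangle .$$

For $i\le N<j$, let $\Phi_{ij}$ be obtained from $\Phi$ by replacing the factor $\phi_i$ with $\phi_j$. These vectors are orthonormal, and $\bL\Phi_{ij}=(\mu_j-\mu_i)\Phi_{ij}$. In the definition of $\bB\Phi$, expand each $B\phi_i$ in the basis $(\phi_j)$. The terms with $j\le N$, $j\ne i$, contain a repeated factor, and the term $j=i$ has coefficient zero. So
$$\bB\Phi=\sum_{i\le N<j}\langle\phi_j,B\phi_i\rangle\,\Phi_{ij}.$$
The Cauchy--Schwarz inequality gives $|\partial_ta_t|\le\sigma_N(t)\|\bL^{1/2}\Theta(t)\|$. With $X=\int_0^t\|\bL^{1/2}\Theta\|^2ds$, we obtain
\begin{equation}\label{eq:aX}
|a_t-1|\le\sqrt{\Sigma_N(t)\,X}.
\end{equation}

On the other hand, \eqref{eq:Theta} gives $|a_t|\le\|\Theta(t)\|=\sqrt{1-2\kappa X}\le1-\kappa X$. Hence
$$\kappa X\le|a_t-1|\le\sqrt{\Sigma_N(t)\,X},$$
and so $X\le\Sigma_N(t)/\kappa^2$. Substituting this in \eqref{eq:aX} proves Proposition \ref{prop:det}. \qed

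\section{Optimality of the rate; proof of Proposition \ref{prop:sharp}}\label{sec:sharp}

We use the suspension of the cat map, which Arnold, Zeldovich, Ruzmaikin and Sokolov \cite{AZRS} introduced in dynamo theory. Let $\T^2=\R^2/\Z^2$ and
$Q=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
The matrix $Q$ is positive definite, so $Q^z$ is defined for real $z$. The map $(x,z)\mapsto(Qx,z-1)$ is an isometry of $\T^2\times\R$ with the metric $|Q^zdx|^2+dz^2$. Let $\Omega$ be the quotient. Its volume form is $dx\,dz$, and $e=\partial_z$ is a divergence-free unit vector field.

Fix $0\ne\xi\in\Z^2$. The vectors $Q^n\xi$, $n\in\Z$, are distinct and non-zero. Hence
$$f\longmapsto\sum_{n\in\Z}f(z-n)\,e^{2\pi i\,Q^n\xi\cdot x}$$
is an isometry of $L^2(\R)$ into $\cH$. On its range, \eqref{eq:AD} with $u=Ue$ becomes
$$\partial_tf+U\partial_zf=\kappa\,\partial_z^2f-\kappa W(z)f,\qquad W(z)=4\pi^2|Q^{-z}\xi|^2 .$$
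The eigendirections of $Q$ have irrational slope, so $W(z)\to\infty$ as $|z|\to\infty$.

Choose $R$ such that $\kappa W\ge U^2/(4\kappa)$ for $|z|\ge R$. Put
$$\chi(z)=\max(-R,\min(z,R)),\qquad \beta=\frac U{2\kappa},\qquad g=e^{-\beta\chi}f .$$
Integration by parts gives
$$\frac12\frac d{dt}\|g\|^2=-\kappa\|\partial_zg\|^2-\int_\R\big(\kappa W+U\beta\chi'-\kappa\beta^2\chi'^2\big)|g|^2\,dz\le-\frac{U^2}{4\kappa}\|g\|^2 ,$$
since $U\beta-\kappa\beta^2=U^2/(4\kappa)$. Therefore $\|f(t)\|\le e^{2\beta R}e^{-U^2t/(4\kappa)}\|f(0)\|$. Any non-zero $\theta_0$ in the range of the isometry has the required property. \qed

\appendix
\section{Standard parabolic theory: proof of Proposition \ref{prop:wp}}\label{ap:wp}

(i) The form $\kappa\langle\nabla f,\nabla g\rangle+\langle f,B(s)g\rangle$ is measurable in $s$ and uniformly bounded on $\cV$ for $s\le t$. For $f=g$ its real part is $\re\kappa\,\|\nabla f\|^2$. By the theorem of J.-L.~Lions \cite[Chapter 3]{LM}, the map
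$$\theta\longmapsto\big(\theta'+\kappa L\theta+B\theta,\ \theta(0)\big)$$
is an isomorphism from $L^2(0,t;\cV)\cap H^1(0,t;\cV')$ onto $L^2(0,t;\cV')\times\cH$. It is affine in $\kappa$, so its inverse is holomorphic. Contractivity follows from the identity
$$\|\theta(t)\|^2+2\re\kappa\int_0^t\|\nabla\theta\|^2\,ds=\|\theta_0\|^2 .$$

(ii) This identity bounds $F=-B\theta$ in $L^2(0,t;\cH)$. By Duhamel's formula, the $j$-th coefficient of $\theta(s)-e^{-\kappa sL}\theta_0$ is
$$y_j(s)=\int_0^se^{-\kappa\mu_j(s-s')}F_j(s')\,ds',\qquad F_j=\langle\phi_j,F\rangle .$$
The inequalities of Cauchy--Schwarz and Young give
$$\mu_j|y_j(t)|^2\le\frac{\|F_j\|_{L^2(0,t)}^2}{2\re\kappa},\qquad
\mu_j\|y_j\|_{L^2(0,t)}\le\frac{\|F_j\|_{L^2(0,t)}}{\re\kappa}.$$
Both claims follow by summing over $j$ and using the corresponding properties of $e^{-\kappa sL}\theta_0$.

(iii) We use the Dirichlet quotient, as in \cite{BT,Po}. Let $\theta_0\ne0$. For small $s_0>0$, $\theta(s_0)$ is a non-zero element of $\cV$. For $s\ge s_0$, and as long as $\theta\ne0$, the quotient $\varrho=\|\nabla\theta\|^2/\|\theta\|^2$ satisfies
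$$\frac12\varrho'=\frac{-\kappa\|(L-\varrho)\theta\|^2-\re\langle(L-\varrho)\theta,B\theta\rangle}{\|\theta\|^2}\le\frac{\|u(s)\|_{L^\infty}^2}{4\kappa}\,\varrho .$$
So $\varrho$ is bounded on bounded time intervals. Since $(\log\|\theta\|)'=-\kappa\varrho$, the solution never vanishes. Finally, $S_\kappa(t)^*$ is the propagator over $[0,t]$ of the flow $s\mapsto-u(t-s)$, so it is injective as well. \qed

\begin{thebibliography}{99}
\bibitem{Ag} S.~Agmon, \emph{Lectures on Elliptic Boundary Value Problems}, Van Nostrand, 1965.
\bibitem{AX} C.~An and X.~Xu, \emph{Lower bounds for advection-diffusion equations: an exploration with AI-generated proofs}, arXiv:2605.20623.
\bibitem{AZRS} V.~I.~Arnold, Ya.~B.~Zeldovich, A.~A.~Ruzmaikin and D.~D.~Sokolov, \emph{A magnetic field in a stationary flow with stretching in Riemannian space}, Sov. Phys. JETP 54 (1981), 1083--1086.
\bibitem{AM} M.~Avellaneda and A.~J.~Majda, \emph{An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows}, Comm. Math. Phys. 138 (1991), 339--391.
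\bibitem{BT} C.~Bardos and L.~Tartar, \emph{Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines}, Arch. Rational Mech. Anal. 50 (1973), 10--25.
\bibitem{Ba} G.~K.~Batchelor, \emph{Small-scale variation of convected quantities like temperature in turbulent fluid, Part 1}, J. Fluid Mech. 5 (1959), 113--133.
\bibitem{CF} P.~Constantin and C.~Foias, \emph{Global Lyapunov exponents, Kaplan--Yorke formulas and the dimension of the attractors for 2D Navier--Stokes equations}, Comm. Pure Appl. Math. 38 (1985), 1--27.
\bibitem{CKRZ} P.~Constantin, A.~Kiselev, L.~Ryzhik and A.~Zlato\v{s}, \emph{Diffusion and mixing in fluid flow}, Ann. of Math. 168 (2008), 643--674.
\bibitem{De} S.~A.~Denisov, \emph{The generic behavior of solutions to some evolution equations: asymptotics and Sobolev norms}, Discrete Contin. Dyn. Syst. 30 (2011), 77--113.
\bibitem{FI} Y.~Feng and G.~Iyer, \emph{Dissipation enhancement by mixing}, Nonlinearity 32 (2019), 1810--1851.
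\bibitem{Ga} J.~B.~Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.
\bibitem{GK} I.~C.~Gohberg and M.~G.~Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., 1969.
\bibitem{Gu} S.~A.~Guda, \emph{Completeness of the Floquet solutions to the problem of a solid oscillating in a fluid}, Siberian Math. J. 50 (2009), 405--414.
\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, arXiv:2411.10419.
\bibitem{He} M.~R.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983), 453--502.
\bibitem{Ko} H.~K\"onig, \emph{A formula for the eigenvalues of a compact operator}, Studia Math. 65 (1979), 141--146.
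\bibitem{Ku} P.~Kuchment, \emph{Floquet Theory for Partial Differential Equations}, Birkh\"auser, 1993.
\bibitem{LM} J.-L.~Lions and E.~Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications, Vol. I}, Springer, 1972.
\bibitem{LH} W.~Liu and G.~Haller, \emph{Strange eigenmodes and decay of variance in the mixing of diffusive tracers}, Physica D 188 (2004), 1--39.
\bibitem{MD} C.~J.~Miles and C.~R.~Doering, \emph{Diffusion-limited mixing by incompressible flows}, Nonlinearity 31 (2018), 2346--2359.
\bibitem{Pi} R.~T.~Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals 4 (1994), 1091--1110.
\bibitem{Po} C.-C.~Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996), 521--539.
\bibitem{Ra} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
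\bibitem{RHG} D.~Rothstein, E.~Henry and J.~P.~Gollub, \emph{Persistent patterns in transient chaotic fluid mixing}, Nature 401 (1999), 770--772.
\bibitem{Ro} K.~Rowan, \emph{Superexponential dissipation enhancement on $\T^d$}, arXiv:2509.02081.
\bibitem{SW} A.~Sagiv and M.~I.~Weinstein, \emph{Effective gaps in continuous Floquet Hamiltonians}, SIAM J. Math. Anal. 54 (2022), 986--1021; arXiv:2105.00958.
\bibitem{St} D.~Stacy, \emph{Lyapunov exponents for passive scalars in white-in-time flows}, arXiv:2609.26588.
\bibitem{Te} R.~Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, 1997.
\end{thebibliography}

\end{document}
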